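# A tame–wild dichotomy for stability conditions on finite-dimensional algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the following are equivalent for a finite-dimensional algebra over an algebraically closed field: its $g$-fan is dense; it is $E$-tame; its moduli spaces of stable modules have dimension at most one; every irreducible component of its moduli spaces of semistable modules is a product of projective spaces. For every other algebra, the dimensions of the moduli spaces grow quadratically and singular components occur. We deduce Weyman's conjecture that the moduli spaces of a tame algebra are products of projective spaces. We also solve a problem of Asai and Iyama: the closure of every TF equivalence class is a simplicial cone, in which the class is open.

## 1. Introduction

Let $A$ be a basic finite-dimensional algebra with $n$ simple modules over an algebraically closed field $k$ of any characteristic. A *weight* is an element of $K_0(\operatorname{proj}A)=\mathbb Z^n$, viewed as a linear form on dimension vectors. The classes of 2-term presilting complexes span the *$g$-fan* in $\mathbb R^n$. The interiors of its maximal cones are the *chambers*. The purpose of [AI1, AI2] is to understand what lies outside this fan.

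There are three natural ways to say that $A$ is tame from this point of view.

* $A$ is *$g$-tame* if the $g$-fan is dense in $\mathbb R^n$.
* A weight $\theta$ is *tame* if $\operatorname{Hom}(f,g[1])=0$ for some 2-term complexes of projectives $f,g$ of class $\theta$, and *wild* otherwise. $A$ is *$E$-tame* if all weights are tame.
* One can ask that King's moduli spaces $\mathcal M_\theta(d)\supseteq\mathcal M^{\rm st}_\theta(d)$ of $\theta$-semistable and $\theta$-stable modules be as simple as they are for tame quivers. All varieties here carry their reduced structure.

### Previous results

Representation-tame algebras are $g$-tame and $E$-tame [PY, GLS]. Versions of tameness have been compared for special classes, such as concealed algebras [BGR] and Jacobian algebras [HY]. Mousavand and Paquette [MP] proved that all moduli spaces are finite if and only if the $g$-fan contains every weight, and they note that such algebras are $g$-tame. To my knowledge, neither implication between $g$-tameness and $E$-tameness was known in general.

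Weyman conjectured that for tame $A$, the moduli space of every irreducible component of a module variety is a product of projective spaces [CC, Conjecture 17]. The converse was also proposed, but it fails for wild local algebras. Results of this kind are known for quivers [Do], quasi-tilted algebras [Bo], special biserial algebras [CCKW] and clannish algebras [Gi]. For general tame algebras, Chindris and Kinser [CK] proved that the components of the moduli spaces are rational. They point out that it was unknown even whether the curves of stable modules are smooth.

### New results

**Theorem A.** *The following are equivalent.*

1. *$A$ is $g$-tame.*
2. *$A$ is $E$-tame.*
3. *$\dim\mathcal M^{\rm st}_\theta(d)\le1$ for all $\theta$ and $d$.*
4. *Every irreducible component of every $\mathcal M_\theta(d)$ is a product of projective spaces.*
5. *Every irreducible component of every $\mathcal M_\theta(d)$ is smooth.*

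*If these conditions fail, there is $c>0$ such that $\dim\mathcal M^{\rm st}_\eta(d)>c|d|^2$ for pairs $(\eta,d)$ with arbitrarily large total dimension $|d|$.*

Behind this is a local statement, valid for every algebra.

**Theorem B.**

(a) *A weight is tame if some positive multiple of it is tame. The wild weights are exactly the lattice points of an open cone $\mathsf{Wild}\subseteq\mathbb R^n$, which need not be convex.*

(b) *The union of $\mathsf{Wild}$ and the chambers is dense in $\mathbb R^n$.*

(c) *If $\theta$ is tame, then for all $d$ we have $\dim\mathcal M_\theta^{\rm st}(d)\le1$, and every irreducible component of $\mathcal M_\theta(d)$ is a product of projective spaces.*

We also obtain Weyman's statement in its original form.

**Theorem C.** *Let $A$ be representation-tame, and let $Z$ be an irreducible component of a module variety with $Z^{\rm ss}_\theta\ne\emptyset$. Then $Z^{\rm ss}_\theta/\!/\mathrm{GL}(d)$ is a product of projective spaces.*

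Finally, [AI2, Problem 1.1] asks whether the closure of a TF equivalence class is polyhedral, whether it is simplicial, and whether the class is open in it. This was known inside the $g$-fan, and for classes containing a lattice point when $A$ is hereditary or $E$-tame. The conjectural description by canonical decompositions in [AI1] was disproved in [YZ]. Nevertheless, all three answers are positive.

**Theorem D.** *Let $\mathcal A$ be an abelian length category with finitely many simple objects, and let $E\subseteq\operatorname{Hom}(K_0(\mathcal A),\mathbb R)$ be a TF equivalence class. Then $\overline E$ is a simplicial polyhedral cone and $E$ is open in $\overline E$. If $E$ contains a lattice point, then $E=\sum_{i=1}^r\mathbb R_{>0}\eta_i$, where $\eta_1,\dots,\eta_r$ are part of a basis of $\operatorname{Hom}(K_0(\mathcal A),\mathbb Z)$.*

Section 2 proves Theorem D and is independent of the rest. Sections 3–7 prove Theorems A–C.

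### Notation

For a real linear form $\theta$, let $\overline{\mathcal T}_\theta$ (resp. $\mathcal T_\theta$) consist of the objects all of whose nonzero quotients have $\theta\ge0$ (resp. $\theta>0$). Let $\overline{\mathcal F}_\theta$ (resp. $\mathcal F_\theta$) consist of the objects all of whose nonzero subobjects have $\theta\le0$ (resp. $\theta<0$).

Then $(\overline{\mathcal T}_\theta,\mathcal F_\theta)$ and $(\mathcal T_\theta,\overline{\mathcal F}_\theta)$ are torsion pairs [BKT]. Two forms are *TF equivalent* if they give the same two torsion pairs. The semistable objects form the abelian category $\mathcal W_\theta=\overline{\mathcal T}_\theta\cap\overline{\mathcal F}_\theta$, whose simple objects are the stable ones.

## 2. TF equivalence classes are simplicial

We view the cone as the dual of a tilted heart, as in [BPPW]. We then apply the classical argument that finite-dimensional lattice cones are simplicial.

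**Lemma 2.1.** *Let $\mathcal Q$ be an essentially small abelian category with $K_0(\mathcal Q)$ finitely generated. The cone $\Gamma$ of additive functions $\mathcal Q\to\mathbb R_{\ge0}$ is simplicial.*

*Proof.* For $\alpha,\beta\in\Gamma$ put
$$(\alpha\wedge\beta)(X)=\inf\sum_i\min\{\alpha(X_i/X_{i-1}),\ \beta(X_i/X_{i-1})\},$$
where the infimum is over all finite filtrations of $X$.

This function is additive. Indeed, let $0\to X'\to X\to X''\to0$ be exact. Concatenating filtrations gives subadditivity. Conversely, a filtration of $X$ induces filtrations of $X'$ and $X''$, and each of its factors is an extension of the two corresponding factors. Since $\min(a+a',b+b')\ge\min(a,b)+\min(a',b')$, this gives superadditivity.

From the formula, $\alpha\wedge\beta$ is the greatest additive function below both $\alpha$ and $\beta$. Also $(\alpha+\delta)\wedge(\beta+\delta)=\alpha\wedge\beta+\delta$ for $\delta\in\Gamma$. Hence $\alpha\wedge\beta+\alpha'\wedge\beta$ is the greatest lower bound of $\alpha+\alpha'$, $\alpha+\beta$, $\alpha'+\beta$ and $2\beta$. It follows that
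$$(\alpha+\alpha')\wedge\beta\le\alpha\wedge\beta+\alpha'\wedge\beta.\tag{2.1}$$

The cone $\Gamma$ is closed, finite-dimensional and contains no line, so it is generated by its extremal rays. If $\alpha,\beta$ lie on distinct extremal rays, then $\alpha\wedge\beta$ is a multiple of both, so it is zero.

A linear relation among generators of distinct extremal rays can be written as $\gamma:=\sum_{i\in I}\alpha_i=\sum_{j\in J}\alpha_j$. Here $I\cap J=\emptyset$, and the $\alpha$'s are nonzero and lie on distinct extremal rays. By (2.1),
$$\gamma=\gamma\wedge\gamma\le\sum_{i,j}\alpha_i\wedge\alpha_j=0.$$
So $I=J=\emptyset$, and the extremal rays are linearly independent. ∎

*Proof of Theorem D.* Fix $\theta\in E$. We first note that $\eta\in E$ if and only if
$$\eta>0\text{ on }\mathcal T_\theta\setminus0,\qquad\eta=0\text{ on }\mathcal W_\theta,\qquad\eta<0\text{ on }\mathcal F_\theta\setminus0.\tag{2.2}$$
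Necessity is clear. For sufficiency, every object of $\overline{\mathcal T}_\theta$ is an extension of objects of $\mathcal T_\theta$ and $\mathcal W_\theta$, and dually. So (2.2) implies that each of the four classes of $\theta$ is contained in the corresponding class of $\eta$. This forces the torsion pairs to coincide.

Let $\mathcal H\subset D^b(\mathcal A)$ consist of the complexes $X$ with $H^0X\in\overline{\mathcal T}_\theta$, $H^{-1}X\in\mathcal F_\theta$ and no other cohomology. It is the heart of a bounded t-structure [HRS], so $K_0(\mathcal H)=K_0(\mathcal A)$. The function $\theta$ is nonnegative on $\mathcal H$ and vanishes exactly on $\mathcal W_\theta$. Thus $\mathcal W_\theta$ is a Serre subcategory of $\mathcal H$.

Put $\mathcal Q=\mathcal H/\mathcal W_\theta$. The real additive functions on $\mathcal Q$ are exactly the linear forms on $K_0(\mathcal A)$ that vanish on $\mathcal W_\theta$. By (2.2), $E$ consists of those which are positive on all nonzero objects of $\mathcal Q$. If $\eta$ is merely nonnegative, then $\eta+\varepsilon\theta\in E$ for all $\varepsilon>0$. So $\overline E$ is the cone of Lemma 2.1, and it is simplicial.

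The complement $\overline E\setminus E$ is the union of the faces $\{\eta\in\overline E:\eta(X)=0\}$ for $0\ne X\in\mathcal Q$. There are only finitely many faces, so this complement is closed.

If $\theta$ is integral, it bounds the lengths of filtrations in $\mathcal Q$, so $\mathcal Q$ is a length category. Then $K_0(\mathcal Q)$ is free on the simple objects, and it is a quotient of $K_0(\mathcal A)$. The dual basis $\eta_1,\dots,\eta_r$ has the required properties. ∎

## 3. Presentations

A *presentation* is a map $f:P^{-1}\to P^0$ in $\operatorname{proj}A$. Its weight is $x=[P^0]-[P^{-1}]$. We write $V(x)=\operatorname{Hom}(P^{-1},P^0)$ for the choice of terms with no common summand. We put $u=[A]$, so that $u(N)=\dim N$. "General" means "in a dense Zariski open set".

Let $C_f=\operatorname{Coker}f$ and $K_f=\operatorname{Ker}\nu f$, where $\nu$ is the Nakayama functor. For a module $N$, the map $\operatorname{Hom}(f,N)$ has kernel $\operatorname{Hom}(C_f,N)$ and cokernel
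$$E(f,N)\cong D\operatorname{Hom}(N,K_f).$$
Hence $x(N)=\dim\operatorname{Hom}(C_f,N)-\dim E(f,N)$. Since $E(f,-)$ is right exact and $\operatorname{Hom}(C_f,-)$ is left exact,
$$E(f,N)=0\Rightarrow N\in\overline{\mathcal T}_x,\qquad\operatorname{Hom}(C_f,N)=0\Rightarrow N\in\overline{\mathcal F}_x.\tag{3.1}$$
If $x(N)=0$, we put $c_f(N)=\det\operatorname{Hom}(f,N)$.

Write $E(f,g)=E(f,C_g)=\operatorname{Hom}(f,g[1])$. Let $e(x,y)$ be the minimum of $\dim E(f,g)$ over presentations of weights $x$ and $y$. Taking direct sums shows that $e$ is subadditive in each variable. A weight $\theta$ is tame exactly when $e(\theta,\theta)=0$.

We use the following known results.

**(P1)** [DF] For any choice of terms, $e(x,y)$ is the general value of $\dim E(f,g)$. Each weight has a *canonical decomposition* $\theta=\sum m_i\theta_i$ with distinct $\theta_i$. A general element of $V(\theta_i)$ is indecomposable, and a general element of $V(\theta)$ is a direct sum with $m_i$ summands of weight $\theta_i$ for each $i$. If $\theta$ is tame, a general element of $V(a\theta)$ is a sum of $a$ presentations of weight $\theta$. In particular, $e(a\theta,y)=a\,e(\theta,y)$ and $e(y,a\theta)=a\,e(y,\theta)$ for tame $\theta$.

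**(P2)** [AI1, Theorem 1.5], [Fe] If $N\in\overline{\mathcal T}_\theta$ (resp. $N\in\overline{\mathcal F}_\theta$), there is $a\ge1$ such that $E(f,N)=0$ (resp. $\operatorname{Hom}(C_f,N)=0$) for general $f\in V(a\theta)$. If $\theta$ is tame, one can take $a=1$.

**(P3)** A weight $\theta\in\mathbb Z^n$ with $\mathcal W_\theta=0$ lies in a chamber [As, Theorem 3.17]. The weights of the distinct indecomposable summands of a 2-term presilting complex are part of a basis of $\mathbb Z^n$ [AIR].

**(P4)** [Ki] Let $G=\mathrm{GL}(d)$ act on the module variety $\operatorname{rep}(A,d)$. Then $\mathcal M_\theta(d)$ is a projective good quotient of the semistable locus, and its points correspond to direct sums of stable modules. It is the Proj of the ring of semi-invariants, in which $c_f$ has degree $a$ for $f\in V(a\theta)$. Over $\mathcal M_\theta^{\rm st}(d)$, the quotient map is a principal $G/\mathbb G_m$-bundle.

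The next two lemmas are standard in spirit; compare [DF] and [MP, §2].

**Lemma 3.1.** *Suppose $E(f,g)=0=E(g,f)$, and let $O\ni f$ and $O'\ni g$ be open neighbourhoods. Then every presentation in some neighbourhood of $f\oplus g$ is isomorphic to $f'\oplus g'$ with $f'\in O$ and $g'\in O'$.*

*Proof.* Consider the map $(a,b,f',g')\mapsto a(f'\oplus g')b$, where $a,b$ are automorphisms of the two terms. Its differential at $(1,1,f,g)$ has cokernel $E(f,g)\oplus E(g,f)=0$. So the map is smooth, hence open, near that point. ∎

**Lemma 3.2.** *Let $V=\operatorname{Hom}(P^{-1},P^0)$ have weight $x$. Let $Z$ be an irreducible variety with a morphism $z\mapsto N_z$ to $\operatorname{rep}(A,d)$. Put*
$$I=\{(z,\pi,f):\ \pi:P^0\twoheadrightarrow N_z,\ f\in V,\ \pi f=0\}.$$
*Then $I\to Z$ is open, and the image*
$$Y(Z)=\{f\in V:\ C_f\text{ surjects onto some }N_z\}$$
*is irreducible or empty. If $Z$ is a $G$-stable subvariety of $\operatorname{rep}(A,d)$, then*
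$$\operatorname{codim}Y(Z)\ge\dim G-\dim Z-x(d).$$

*Proof.* The pairs $(z,\pi)$ form an open subset of a vector bundle over $Z$. For each such pair, the map $V\to\operatorname{Hom}(P^{-1},N_z)$, $f\mapsto\pi f$, is onto. So $I$ is a vector bundle over this open subset. If nonempty, it is irreducible, smooth over $Z$, and of dimension $\dim Z+\dim V+x(d)$. When $Z$ is $G$-stable, $G$ acts freely on the fibres of $I\to V$, because $\pi$ is onto. ∎

**Lemma 3.3.** *For weights $x,y$ and classes $p,q$ of projective modules,*
$$e(x,y+q)-e(x+p,y+q)\ \ge\ e(x,y)-e(x+p,y).$$

*Proof.* Write $p=[P]$ and $q=[Q]$. Take general presentations $f:P^{-1}\oplus P\to P^0$ and $g:Q^{-1}\oplus Q\to Q^0$ of weights $x$ and $y$. Their restrictions $f'$ to $P^{-1}$ and $g'$ to $Q^{-1}$ are general of weights $x+p$ and $y+q$.

For every $N$ there is a natural exact sequence
$$\operatorname{Hom}(P,N)\to E(f,N)\to E(f',N)\to0.$$
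Let $J(N)$ be the image of the first map. The two sides of the claimed inequality are $\dim J(C_{g'})$ and $\dim J(C_g)$. The functor $J$ preserves surjections, and $C_{g'}$ surjects onto $C_g$. ∎

## 4. Tame regions contain chambers

**Proposition 4.1.** *Let $U\subseteq\mathbb R^n$ be a nonempty open cone all of whose lattice points are tame. Then $U$ meets a chamber.*

*Proof.* The case $n=1$ is clear. Otherwise choose a weight $\theta\in U$ not proportional to $u$. Let $L=\mathbb Z\theta\oplus\mathbb Zu$, with determinant normalized by $\det(\theta,u)=1$.

Call $(x,y)\in L^2$ a *Farey pair* if $\det(x,y)=1$, both $\det(x,u)$ and $\det(y,u)$ are positive, and the segment $[x,y]$ lies in $U$. An example is $(\theta,N\theta+u)$ for large $N$. Choose a Farey pair $(x,y)$ for which $m=e(x,y)$ is minimal, and let $\sigma$ be the cone it spans.

*Step 1. If $a,b\in L\cap\sigma$ and $\Delta=\det(a,b)>0$, then $e(a,b)=m\Delta$.*

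By (P1) we may assume that $a$ is primitive in $L$. Write $a=sx+ty$ with $s>0$ and $t\ge0$. Then $sb=\det(b,y)\,a+\Delta y$, with nonnegative coefficients. Since $e(a,a)=e(y,y)=0$, subadditivity gives
$$s\,e(a,b)\le\Delta\,e(a,y)\le\Delta sm.$$

For the reverse inequality, choose $b'\in L$ with $\det(a,b')=1$. After adding a large multiple of $a$ to $b'$, we have $\Delta b'=ra+b$ with $r\ge0$. Then $(a,b')$ is a Farey pair, so
$$\Delta m\le\Delta\,e(a,b')\le e(a,b).$$

*Step 2. $m=0$.*

For large $N$, both $p=\theta+Nu$ and $q=u$ are classes of projective modules, and $\det(p,q)=1$. Choose $a,b\in L$ in the interior of $\sigma$ with $\det(a,b)>0$. Rescale them so that Step 1 applies to all four pairs formed from $a$ or $a+p$ and $b$ or $b+q$. Lemma 3.3 then reads
$$-m\det(p,b+q)\ge-m\det(p,b).$$
Hence $m\le0$.

*Step 3. The weight $z=x+y$ lies in a chamber.*

We have $x=\alpha z-\beta u$ and $y=\alpha'z+\beta u$ with $\alpha,\alpha',\beta>0$. Suppose that $0\ne M\in\mathcal W_z$. Then $M\in\mathcal F_x$ and $y(M)>0$.

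By Step 2 there are $f,g$ of weights $x,y$ with $E(f,g)=0$. By (3.1), $C_g\in\overline{\mathcal T}_x$, so $\operatorname{Hom}(C_g,M)=0$. This contradicts $y(M)>0$. Therefore $\mathcal W_z=0$, and (P3) applies. ∎

## 5. Moduli spaces at a tame weight

Throughout this section $\theta$ is tame, with canonical decomposition $\theta=\sum_{i=1}^rm_i\theta_i$. Stability refers to $\theta$, and $V_i=V(\theta_i)$.

Decomposing two general elements of $V(\theta)$ shows that $e(\theta_i,\theta_j)=0$ for all $i,j$. If $N$ is semistable, then $\operatorname{Hom}(f,N)$ is bijective for general $f\in V(\theta)$, by (P2). The same then holds for the summands of $f$. Thus
$$N\in\mathcal W_\theta\ \Longrightarrow\ \theta_i(N)=0\ \text{ and }\ c_f(N)\ne0\text{ for general }f\in V_i.\tag{5.1}$$

Choose dense open sets $V_i^\circ\subseteq V_i$ consisting of indecomposable presentations $f$ such that $E(f,g)=0=E(g,f)$ for general $g\in V_j$, for every $j$. By (3.1), each $f\in V_i^\circ$ satisfies $C_f\in\overline{\mathcal T}_\theta$ and $K_f\in\overline{\mathcal F}_\theta$.

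Say that $f$ *meets* a stable module $B$ if $c_f(B)=0$. The image of a map from $\overline{\mathcal T}_\theta$ to $\overline{\mathcal F}_\theta$ is semistable. So if $C_g\in\overline{\mathcal T}_\theta$, then $g$ meets $B$ exactly when $C_g$ surjects onto $B$. Composing this surjection with a nonzero map $B\to K_f$ shows:
$$C_g\in\overline{\mathcal T}_\theta\text{ and }f,g\text{ meet the same stable module}\ \Longrightarrow\ E(f,g)\ne0.\tag{5.2}$$

**Lemma 5.1.** *$\dim\mathcal M^{\rm st}_\theta(d)\le1$.*

*Proof.* Suppose that a component has closure $Y\subseteq\mathcal M_\theta(d)$ of dimension $s\ge2$. The semi-invariants $c_f$, $f\in V(\theta)$, have no common zero on $Y$. For general $f$ and $g$, the locus $c_f=c_g=0$ in the projective variety $Y$ is nonempty of dimension at least $s-2$. It meets the non-stable part of $Y$ in dimension at most $s-3$, and not at all if $s=2$. So $f$ and $g$ meet a common stable module. But $E(f,g)=0$, which contradicts (3.1) and (5.2). ∎

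### 5.1. Stable curves

A *stable curve* is a one-dimensional irreducible component $C$ of some $\mathcal M^{\rm st}_\theta(d)$. Let $Z_C$ be its preimage in $\operatorname{rep}(A,d)$, which is irreducible. Let $X=X_C$ be its smooth projective model.

By Tsen's theorem and Hilbert's Theorem 90, the principal bundle $Z_C\to C$ has a rational section. Choosing an $A$-stable lattice in the resulting $A\otimes k(X)$-module gives a vector bundle $\mathcal B$ of $A$-modules on $X$. Let $\mathcal B_1,\dots,\mathcal B_n$ be its vertex components, and put
$$\mathcal L(x)=\bigotimes_j(\det\mathcal B_j)^{-x_j}.$$
If $f$ has weight $x$ and $x(d)=0$, then $c_f$ is a section of $\mathcal L(x)$. In particular, $\deg\mathcal L(\theta)\ge0$.

Choose the lattice so that $\deg\mathcal L(\theta)$ is minimal. Then every fibre $\mathcal B|_p$ is semistable, by Langton's argument [La]. Indeed, if $\mathcal B|_p$ had a quotient $N$ with $\theta(N)<0$, replacing $\mathcal B$ by $\operatorname{Ker}(\mathcal B\to N)$ would add $\theta(N)$ to the degree.

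We obtain a birational morphism $X\to\overline C\subseteq\mathcal M_\theta(d)$. By (5.1), the sections $c_f$, $f\in V_i$, generate $\mathcal L(\theta_i)$. Put
$$\delta_i(C)=\deg\mathcal L(\theta_i)\ge0.$$
For general $f\in V_i$, the section $c_f$ has $\delta_i(C)$ zeros counted with multiplicity, and these avoid any prescribed finite set. Moreover $\sum_im_i\delta_i(C)>0$, since a semi-invariant of positive degree vanishes somewhere on the projective curve $\overline C$.

**Proposition 5.2.** *For each stable curve $C$ there is an index $i(C)$ with $\delta_{i(C)}(C)=1$ and $\delta_j(C)=0$ for $j\ne i(C)$. In particular $X_C\cong\mathbb P^1$. The map $C\mapsto i(C)$ is injective. If $i$ is not in its image, then $E(f,f)=0$ for general $f\in V_i$.*

*Proof.* *Step 1. If $\delta_i(C)>0$ and $\delta_j(C)>0$, then $i=j$.*

By Lemma 3.2, the modules in $Z_C$ met by some member of $V_i^\circ$ form an open set, and it is nonempty. The same holds for $j$. So some $B\in Z_C$ is met by both some $f\in V_i^\circ$ and some $g\in V_j^\circ$. Choose general $f'\in V_i^\circ$ and $g'\in V_j^\circ$. These do not meet $B$.

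Consider the space of presentations with the same terms as $f\oplus g$. In it, the locus $Y(B)$ is irreducible and contains $f\oplus g'$ and $f'\oplus g$. Apply Lemma 3.1 at these two points. The two resulting neighbourhoods have a common point $F\in Y(B)$.

Thus $F$ is a sum of two indecomposables, exactly one of which meets $B$. That summand has weight $\theta_i$ by the first description, and weight $\theta_j$ by the second. By Krull–Schmidt, $i=j$.

*Step 2. Suppose $\delta_i(C)>0$ and $\delta_i(C')>0$, where $C=C'$ is allowed. Then no member of $V_i^\circ$ meets two non-isomorphic modules $B\in Z_C$ and $B'\in Z_{C'}$.*

If $f$ meets such a pair, then $C_f$ surjects onto $B\oplus B'$. Assuming that this happens, consider two conditions on $(B,B')\in Z_C\times Z_{C'}$.

* Some $f\in V_i^\circ$ has $C_f\twoheadrightarrow B\oplus B'$.
* Some $f_1,f_2\in V_i^\circ$ with $E(f_1,f_2)=0=E(f_2,f_1)$ have $C_{f_1}\twoheadrightarrow B$ and $C_{f_2}\twoheadrightarrow B'$.

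Both conditions are open by Lemma 3.2. The first holds somewhere by assumption. The second holds somewhere, as one sees by taking a general pair $(f_1,f_2)$. So we can fix $(B,B')$ satisfying both. By (5.2), $f_1$ does not meet $B'$ and $f_2$ does not meet $B$.

Let $g\in V_i^\circ$ be general. The irreducible locus $Y(B\oplus B')\subseteq V(2\theta_i)$ contains $f\oplus g$ and $f_1\oplus f_2$. As in Step 1, Lemma 3.1 gives a point $F$ of this locus with two descriptions:

* $F$ has an indecomposable summand meeting neither $B$ nor $B'$.
* $F\cong f_1'\oplus f_2'$ with both summands indecomposable, where $f_1'$ does not meet $B'$ and $f_2'$ does not meet $B$.

Since $F$ meets both modules, $f_1'$ meets $B$ and $f_2'$ meets $B'$. This contradicts Krull–Schmidt.

*Step 3. For general $f\in V_i$, the zeros of $c_f$ on $X$ are simple.*

For all but finitely many $p$, the fibre $\mathcal B|_p$ is stable and $X\to\mathcal M_\theta(d)$ has nonzero differential at $p$. For such $p$, the module $\mathcal B|_{2p}=\mathcal B/\mathcal B(-2p)$ is a non-split self-extension of $\mathcal B|_p$.

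The modules $\mathcal B|_{2p}$ and $(\mathcal B|_p)^{\oplus2}$ have endomorphism rings of dimension at least two. So, as $p$ varies, their orbits sweep out sets of dimension at most $\dim\mathrm{GL}(2d)-1$. By Lemma 3.2, none of these modules is a quotient of $C_f$ for general $f$.

Suppose that $c_f$ has a multiple zero at such a point $p$. The Smith normal form of $\operatorname{Hom}(f,\mathcal B)$ at $p$ shows that $\dim\operatorname{Hom}(C_f,\mathcal B|_{2p})\ge2$. No such map is onto, and all have semistable image. So all land in the submodule $\mathcal B|_p$. Two linearly independent maps $C_f\to\mathcal B|_p$ then give a surjection onto $(\mathcal B|_p)^{\oplus2}$, a contradiction.

*Step 4. Conclusion.*

Steps 1–3 give the assertions about degrees and injectivity. A smooth projective curve with a globally generated line bundle of degree one is $\mathbb P^1$.

Suppose that $i$ is not of the form $i(C)$. There are finitely many stable curves, and finitely many other stable modules of bounded dimension. So a general $f\in V_i^\circ$ meets no stable module of dimension at most $\dim C_f$. A nonzero map $C_f\to K_f$ would have semistable image, and hence would give a stable quotient of $C_f$. Therefore $E(f,f)=0$. ∎

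**Corollary 5.3.** *If $\theta=\ell\theta'$ for a weight $\theta'$ and $\ell\ge1$, then $\theta'$ is tame.*

*Proof.* For $i=i(C)$ we have $m_i=\deg\mathcal L(\theta)=\ell\deg\mathcal L(\theta')$, so $\ell\mid m_i$. Hence the sum of the remaining terms $m_i\theta_i$ lies in $\ell\mathbb Z^n$.

By Proposition 5.2 and the vanishing of $e(\theta_i,\theta_j)$, general presentations of the remaining weights sum to a presilting complex. By (P3), these weights are part of a basis. So $\ell$ divides every $m_i$. Subadditivity applied to $\theta'=\sum(m_i/\ell)\theta_i$ now gives $e(\theta',\theta')=0$. ∎

### 5.2. Products of projective spaces

Fix a semistable module $R$, and an integer $a_C\ge0$ for each stable curve $C$. Consider the family
$$R\oplus\bigoplus_C\bigoplus_{j=1}^{a_C}\mathcal B_C|_{p_{C,j}},\qquad(p_{C,j})\in\prod_CX_C^{a_C}.\tag{5.3}$$
Let $Z$ be any closed $G$-stable subvariety of the module variety that contains these modules. The family induces a morphism
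$$\varphi:\ \prod_C\operatorname{Sym}^{a_C}X_C=\prod_C\mathbb P^{a_C}\longrightarrow Z_\theta^{\rm ss}/\!/G.$$

**Proposition 5.4.** *The morphism $\varphi$ is a closed immersion.*

*Proof.* Take general $f_C\in V_{i(C)}$ and put $F=\bigoplus_Cf_C$. The section $c_{f_C}$ has a single simple zero $q_C$ on $X_C$. It has no zero on the other curves, and it does not vanish at $R$.

Identify $\operatorname{Sym}^{a_C}X_C$ with the projective space of binary forms of degree $a_C$. Up to a nonzero scalar, the restriction of $c_F$ to (5.3) is the product over $C$ of the functionals "evaluate at $q_C$". Each $q_C$ takes infinitely many values, independently of the others. So these restrictions span $H^0(\mathcal O(1,\dots,1))$. Choose $F_0,\dots,F_N$ giving a basis.

The $c_{F_j}$ are semi-invariants of a common weight. By (5.1), whether $c_{F_j}$ vanishes on a semistable module depends only on the stable factors of that module. So the $c_{F_j}$ define a morphism to $\mathbb P^N$ from an open neighbourhood of the image of $\varphi$. Its composite with $\varphi$ is the Segre embedding. Hence $\varphi$ is an immersion, and it is closed because its source is projective. ∎

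*Proof of Theorem B(c).* The dimension bound is Lemma 5.1. Take $Z=\operatorname{rep}(A,d)$, and let $R$ range over direct sums of stable modules lying on no stable curve. Only finitely many choices of $R$ and $(a_C)$ have total dimension vector $d$. The images of the corresponding maps $\varphi$ cover $\mathcal M_\theta(d)$. So every irreducible component is one of these images. ∎

## 6. Wild weights

We need the regularity lemma of Ivanyos, Qiao and Subrahmanyam [IQS]: *if $\mathcal S$ is a linear space of matrices, the maximal rank in $\mathcal S\otimes M_a(k)$ is divisible by $a$.*

To see this in any characteristic, take a central division algebra $\mathcal D$ of degree $a$ over an extension $K$ of $k$. Then $\mathcal S\otimes\mathcal D$ is Zariski dense in $\mathcal S\otimes M_a(\overline K)$, and its elements have rank divisible by $a$.

**Lemma 6.1.** *If $\theta$ is wild, then $e(a\theta,b\theta)\ge ab$ for all $a,b\ge1$.*

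*Proof.* If $e(a\theta,b\theta)=0$, then $ab\theta$ is tame by subadditivity, contrary to Corollary 5.3. So these numbers are positive.

We have $V(a\theta)=V(\theta)\otimes M_a(k)$. Apply the regularity lemma to $\operatorname{Hom}(f,C_g)$ with $g$ fixed, and to $\operatorname{Hom}(g,K_f)$ with $f$ fixed. This shows that $e(a\theta,b\theta)$ is divisible by $a$ and by $b$. The lemma follows for coprime $a,b$.

In general, for $N$ divisible by $ab$,
$$N(N+1)\le e(N\theta,(N+1)\theta)\le\frac{N^2}{ab}\,e(a\theta,b\theta)+N\,e(\theta,\theta).$$
Now let $N\to\infty$. ∎

*Proof of Theorem B(a) and (b).* The first assertion of (a) is Corollary 5.3. Let $\mathsf{Wild}$ be the complement of the closure of the union of the rays through tame weights. It is an open cone containing no tame weight.

Let $\theta$ be wild, $x$ tame and $\ell\ge1$, and put $v=\ell\theta-x$. There is a constant $\kappa$ with $e(y,z)\le\kappa\|y\|\|z\|$ for all $y,z$. Lemma 6.1 and subadditivity give
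$$\ell^2\le e(x+v,x+v)\le\kappa\,(2\|x\|\|v\|+\|v\|^2).$$
So $x/\ell$ cannot be arbitrarily close to $\theta$. Hence $\theta\in\mathsf{Wild}$, which proves (a).

If a nonempty open set misses $\mathsf{Wild}$, then all lattice points in the cone over it are tame. Proposition 4.1 now gives (b). ∎

**Proposition 6.2.** *Suppose that $A$ has a wild weight. Then there is $c>0$ such that, for every $\ell\ge1$, some pair $(\eta,d)$ satisfies*
$$\dim\mathcal M_\eta^{\rm st}(d)>\max(\ell,\ c|d|^2).$$

*Proof.* Let $\theta$ be wild, and let $h$ be the dimension of the degree zero term in $V(\theta)$. Let $g\in V(\ell\theta)$ be arbitrary. Take an exact sequence $0\to L\to C_g\to N\to0$ with $L\in\overline{\mathcal T}_\theta$ and $N\in\mathcal F_\theta$.

By (P2), for suitable $a$, a general $f\in V(a\theta)$ has $E(f,L)=0$ and $\operatorname{Hom}(C_f,N)=0$. By Lemma 6.1,
$$a\ell\le\dim E(f,C_g)=\dim E(f,N)=-a\,\theta(N).$$
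Since $\dim C_g\le\ell h$, the slope $\theta(N)/\dim N$ is at most $-1/h$.

Among the nonzero quotients of $C_g$ of minimal slope, choose one of minimal dimension, and let $d$ be its dimension vector. This quotient is stable for $\eta_d=|d|\theta-\theta(d)u$, and
$$|d|\le\ell h,\qquad\theta(d)\le-|d|/h.$$

There are finitely many such $d$. So for one of them, some irreducible component $Z$ of the $\eta_d$-stable locus has $Y(Z)$ dense in $V(\ell\theta)$. By Lemma 3.2,
$$\dim\mathcal M^{\rm st}_{\eta_d}(d)\ge\dim Z-\dim G+1\ge1-\ell\,\theta(d)\ge1+\max(\ell,\ |d|^2/h^2).\qquad∎$$

**Proposition 6.3.** *If $\dim\mathcal M^{\rm st}_\eta(d)\ge3$, then $\mathcal M_\eta(Nd)$ has a singular irreducible component for all large $N$.*

*Proof.* By (P4), we can choose a smooth irreducible threefold $S$ in the stable locus, and a point $B\in S$ at which $S\to\mathcal M_\eta(d)$ has injective differential. Write $\widehat{\mathcal O}_{S,B}=k[[t]]$ with $t=(t_1,t_2,t_3)$, and let $\mathfrak m$ be its maximal ideal.

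By (P2), there is $F\in V(a\eta)$ with $c_F(B)\ne0$. Let $\Lambda$ be the universal localization of $A$ at $F$ [Sc]. Its modules are the $A$-modules $M$ for which $\operatorname{Hom}(F,M)$ is bijective. In particular, $B$ is a simple $\Lambda$-module. For $\lambda\in\Lambda$, the trace $M\mapsto\operatorname{tr}(\lambda|M)$ is a regular function on the chart $c_F\ne0$ of each moduli space $\mathcal M_\eta(Nd)$.

The family $S$ gives a homomorphism $\Lambda\to M_{|d|}(k[[t]])$. We claim that it is onto modulo every power of $\mathfrak m$.

Modulo $\mathfrak m$, this is Burnside's theorem. Modulo $\mathfrak m^2$, the image meets $M_{|d|}(\mathfrak m/\mathfrak m^2)$ in a sub-bimodule, which has the form $M_{|d|}(W)$ for a subspace $W$. A nonzero tangent vector annihilating $W$ would give a self-extension of $B$ on which $\Lambda$ acts through $M_{|d|}(k)$. That extension would split, contrary to the choice of $S$. So $W=\mathfrak m/\mathfrak m^2$. The claim for higher powers follows by taking products.

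Let $\mathcal Y$ be an irreducible component of $\mathcal M_\eta(Nd)$ containing the image of the direct sum map from $S^N$, and let $y=[B^{\oplus N}]$. Pullback gives a local homomorphism
$$\mathcal O_{\mathcal Y,y}\to k[[t^{(1)},\dots,t^{(N)}]]^{S_N}.$$
Let $\mathfrak n$ be the maximal ideal of the target. Let $J$ be the sum of $\mathfrak n^2$ and the ideal of series of order greater than $N$.

By the claim, every form $h(t)$ of degree $1\le m\le N$ is congruent to some $\operatorname{tr}\lambda$ modulo $\mathfrak m^{N+1}$. Traces are additive on direct sums. So the image of $\mathfrak m_y/\mathfrak m_y^2\to\mathfrak n/J$ contains the power sum $p_h=\sum_ih(t^{(i)})$.

Suppose that $m\ne0$ in $k$, and let $\zeta$ be a primitive $m$-th root of unity. Substitute $t^{(i)}=\zeta^it$ for $i\le m$ and $t^{(i)}=0$ for $i>m$. This kills every symmetric form of degree strictly between $0$ and $m$, and sends $p_h$ to $mh$. So $h\mapsto p_h$ embeds the forms of degree $m$ in the degree $m$ part of $\mathfrak n/J$. Therefore
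$$\dim\mathfrak m_y/\mathfrak m_y^2\ \ge\sum_{\substack{1\le m\le N\\ m\ne0\text{ in }k}}\binom{m+2}{2}.$$
The right side grows like $N^3$, whereas $\dim\mathcal Y\le\dim\operatorname{rep}(A,Nd)=O(N^2)$. So $\mathcal Y$ is singular at $y$ for large $N$. ∎

## 7. Proofs of Theorems A and C

*Proof of Theorem A.* Lattice points in chambers are tame, so the open cone $\mathsf{Wild}$ is disjoint from the chambers. The $g$-fan lies in the closure of the union of the chambers. By Theorem B(a) and (b), both (1) and (2) are therefore equivalent to $\mathsf{Wild}=\emptyset$.

By Theorem B(c), (2) implies (3) and (4). Clearly (4) implies (5).

If (2) fails, Proposition 6.2 shows that (3) fails. It also gives the last assertion, since unbounded moduli dimension forces $|d|$ to be unbounded. Proposition 6.3 then shows that (5) fails. ∎

*Proof of Theorem C.* A representation-tame algebra is $E$-tame [GLS, PY], so Section 5 applies to $\theta$.

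Call a stable module $B$ *ordinary* if $\tau B\cong B$ and $B\cong\mathcal B_C|_p$ for some $C$ and $p$ with $\mathcal B_C|_{2p}$ non-split. By [CB, Theorem D], in each dimension all but finitely many indecomposable modules are fixed by $\tau$. So only finitely many stable modules of dimension at most $|d|$ are not ordinary.

Let $B=\mathcal B_C|_p$ be ordinary. The Auslander–Reiten formulas give
$$\operatorname{Ext}^1(B,B')=0=\operatorname{Ext}^1(B',B)$$
for every stable $B'\not\cong B$, and $\dim\operatorname{Ext}^1(B,B)\le1$. So the modules filtered by $B$ form a block of $\mathcal W_\theta$. Its indecomposable objects are uniserial and determined by their length. They are therefore the modules $\mathcal B_C|_{mp}$, which are uniserial because their consecutive two-step subquotients are non-split. The flat family $\mathcal B_C|_D$, for $D\in\operatorname{Sym}^mX_C$, shows that $\mathcal B_C|_{mp}$ is a limit of direct sums of $m$ fibres.

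Now fix a list of non-ordinary stable factors, an irreducible component $Z'$ of the variety of semistable modules with these factors, and integers $a_C$, with total dimension vector $d$. Take the closure of the set of all modules isomorphic to one in (5.3) with $R\in Z'$. This closure is irreducible.

There are finitely many such closures. By the preceding paragraph, they cover the semistable locus. So the component $Z$ is one of them.

For any $R\in Z'$, the corresponding map $\varphi$ has dense image in $Z^{\rm ss}_\theta/\!/G$. By Proposition 5.4, it is an isomorphism. ∎

**Remark 7.1.** In Theorem A(3), stable modules cannot be replaced by bricks. Let $K$ be the Kronecker algebra. Let $\sigma$ be an automorphism that fixes the vertices and acts nontrivially on the family $(B_t)_{t\in\mathbb P^1}$ of simple regular modules. Form the trivial extension $A=K\ltimes(K_\sigma\oplus K_\sigma)$.

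Every 2-term presilting complex over $K$ is $\sigma$-invariant, so it remains presilting after induction to $A$. Thus $A$ is $g$-tame. However, for $\sigma t\ne t$, each nonzero map $B_t\otimes_KK_\sigma^{\oplus2}=B_{\sigma t}^{\oplus2}\to B_{\sigma t}$ makes $B_t\oplus B_{\sigma t}$ a brick over $A$. These bricks form a two-parameter family.

**Remark 7.2.** These results concern the boundary between tame and wild. They do not settle Demonet's conjecture that a $g$-fan containing every lattice point is finite; see [MP].
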